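# Forms and weighted forms in many variables: an exponential improvement

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be weighted homogeneous of degree $d$, with positive integer weights $w_i<d$. Let $\omega_1<\dots<\omega_\nu$ be the distinct weights, and put
$$D=d/\omega_1,\qquad \sigma=\dim\{x\in\mathbb C^n:\nabla F(x)=0\},\qquad V=N^{(w_1+\dots+w_n)/d}.$$
Let $R_F(N)$ count the integer zeros of $F$ with $|x_i|\le N^{w_i/d}$. One expects
$$R_F(N)=(\mathfrak S\mathfrak J+o(1))\,V/N, \tag{1}$$
where $\mathfrak S$ and $\mathfrak J$ are the singular series and singular integral.

**Previous results.** For two coprime weights and $d>\omega_1\omega_2$, Flores Galiote and Yeon [FY, Theorem 1.2] proved (1) when
$$n-\sigma>(1+\omega_2/\omega_1)\,D\,2^D. \tag{2}$$
They left the case of more than two weights open.

For ordinary forms ($\nu=1$, $D=d$), Birch [B] proved (1) when $n-\sigma>(d-1)2^d$. For the smooth Hasse principle, Browning and Prendiville [BrP] and Diao and Wurzinger [DW1] improved the lower-order terms. The best bound I know of is
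$$n-\sigma\ge 2^{d+1}-3, \tag{3}$$
due to Diao and Wurzinger [DW2], who also prove a smoothly weighted form of (1). Over $\mathbb F_q(t)$, with $q$ and the characteristic large, Hase-Liu [H] needs only quadratically many variables. Over $\mathbb Q$, all the bounds above are at least of order $2^D$.

**New results.** We lower the base of the exponential, and we allow any number of weights.

**Theorem 1.** *Suppose that*
$$n-\sigma\ \ge\ 2^{11}\,\nu\,(D+1)^{\nu+3}\;2^{\left(1-\frac1{1000\nu}\right)D}.$$
*Then $\mathfrak S$ and $\mathfrak J$ converge absolutely, and for some $\delta>0$*
$$R_F(N)=\mathfrak S\mathfrak J\,V/N+O(VN^{-1-\delta}).$$
*If $F$ has nonsingular zeros over $\mathbb R$ and over every $\mathbb Q_p$, then $\mathfrak S\mathfrak J>0$ and $F$ has a nonsingular integer zero.*

For two weights this replaces (2) by $O(D^5\,2^{0.9995D})$. For ordinary forms it replaces (3) by
$$2^{11}(d+1)^4\,2^{0.999d}=O(1.999^d).$$
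The constants are not optimised, and the gain appears only in large degree; for example, it beats (3) for $d\ge10^5$. We therefore also adapt the method of [DW2] to improve (2) for every choice of degree and weights.

**Theorem 2.** *For two coprime weights and $d>\omega_1\omega_2$, formula (1) holds, with the same criterion for $\mathfrak S\mathfrak J>0$, whenever*
$$n-\sigma>\min\{\,2D\cdot2^D,\ \ 8\cdot2^D+16D\,2^{D/2}\,\}.$$

**Method.** Dilated van der Corput differencing (the $q$-analogue, as in [HB] and [DW2]) needs fewer than $D$ steps when $\alpha$ is near a fraction with a suitably factorable denominator. We show that this covers every $\alpha$ except those near a fraction whose denominator is fairly small but has a large prime factor.

Section 6 treats these remaining $\alpha$ and is the main new step. Lowering the degree by $\ell$ through Weyl differencing raises the sum to the power $2^\ell$. We instead shift along $k$-dimensional subspaces and pigeonhole power sums, as in Vinogradov's method (cf. [PPW]). This costs only the power $2\ell\binom{k+\ell}{k}$. The saving is limited in terms of $k$, but it suffices because the denominator is small.

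The isolation of one multihomogeneous component of $F$ follows [FY].

## 2. Preliminaries

Throughout, $N$ is large, and implied constants may depend on $F$, the weights and $\varepsilon$. We write $e(t)=e^{2\pi it}$, $\Delta_h\phi(x)=\phi(x+h)-\phi(x)$ and $\partial_h=h\cdot\nabla$. Averages are denoted by $\mathbb E$. For vectors, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the integer lattice. A *bump* is a smooth function whose support and derivatives of each order are bounded uniformly in all varying parameters. *Negligible* means $O(N^{-A})$ for every $A$.

The variables of weight $\omega_b$ form the *block* $x^{(b)}$. Put $P_b=N^{\omega_b/d}$, $X=P_1=N^{1/D}$ and $\bar x=(x^{(b)}/P_b)_b$. Then $F(x)=NF(\bar x)$.

### 2.1 Standard facts

The first two facts hold over any algebraically closed field. They follow from the affine dimension theorem and Bézout's theorem.

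* **(G1)** The codimension of an intersection of cones is at most the sum of their codimensions. The preimage of a cone under a linear map has codimension at most that of the cone.
* **(G2)** A variety of dimension $t$, defined by equations of bounded degree, has $O(H^t)$ points in any product of sets of size at most $H$.
* **(De)** [De, Théorème 8.4] If $f\in\mathbb F_p[v_1,\dots,v_c]$ has degree $d'$ prime to $p$ and nonsingular leading form, then $|\sum_v e(f(v)/p)|\le(d'-1)^cp^{c/2}$.
* **(Sh)** [Da, Lemma 12.6] Let $A$ be a real symmetric $m\times m$ matrix, and let $U>1$, $0<\eta\le1/U$ and $K\ge1$. Then, counting $h\in\mathbb Z^m$,
$$\#\{|h|<U:\|Ah\|<\eta\}\ll_m K^m\,\#\{|h|<U/K:\|Ah\|<\eta/K\}.$$

We also use that a variety defined over $\mathbb Z$ keeps its dimension modulo all large primes.

### 2.2 Reduction to the minor arcs

Put $S(\alpha)=V^{-1}\sum_{|\bar x|\le1}e(\alpha F(x))$, so that $R_F(N)=V\int_0^1S(\alpha)\,d\alpha$. Put also
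$$E(a/r)=\mathbb E_{x\bmod r}\,e(aF(x)/r),\qquad I(\lambda)=\int_{[-1,1]^n}e(\lambda F(x))\,dx.$$
Thus $\mathfrak S$ is the sum of $E(a/r)$ over reduced fractions modulo 1, and $\mathfrak J=\int_{\mathbb R}I$.

Let $\mathfrak m\subset\mathbb R/\mathbb Z$ be the complement of the arcs $\alpha=a/r+\beta$ with $(a,r)=1$ and $\max(r,N|\beta|)\le X^{1/6}$.

**Lemma 3.** *If $\int_{\mathfrak m}|S|\ll N^{-1-\delta}$ for some $\delta>0$, then the conclusions of Theorem 1 hold.*

*Proof.* For $r\le X$, splitting into residue classes and comparing sums with integrals gives
$$S(a/r+\beta)=E(a/r)I(N\beta)+O\big(r(1+N|\beta|)/X\big).$$
Let $K=X^{1/6}$. The arcs with $\max(r,N|\beta|)\le2K$ are disjoint, and the error term integrates over them to $O(1/(NK))$. Their parts with $\max(r,N|\beta|)>K$ lie in $\mathfrak m$. Hence
$$\sum_{a/r}\int_{K<\max(r,|\lambda|)\le2K}|E(a/r)I(\lambda)|\,d\lambda\ll K^{-6D\delta}+K^{-1}.$$
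This holds for all large $K$. Dyadic summation gives absolute convergence with a power saving in the tail, and the asymptotic formula follows.

By weighted scaling, nonsingular local zeros can be moved into $\mathbb Z_p^n$ and $(-1,1)^n$. Hensel's lemma and the implicit function theorem then give $\mathfrak S,\mathfrak J>0$ as usual (see [B]). By (G2), there are only $O(VX^{\sigma-n})$ singular zeros in the box. This is $o(V/N)$, since $n-\sigma>D$ in both theorems. ∎

Define the *height* of $\alpha$ by
$$\operatorname{ht}(\alpha)=\min_{r\ge1}\max\{r,N\|r\alpha\|\}.$$
At the minimum we have $\alpha=a/r+\beta$ with $(a,r)=1$ and $\operatorname{ht}(\alpha)=r\max(1,N|\beta|)$. Dirichlet's theorem gives $\operatorname{ht}(\alpha)\le N^{1/2}$. Moreover,
$$\operatorname{ht}(\alpha)>X^{1/6}\ \text{ on }\mathfrak m,\qquad \operatorname{meas}\{\operatorname{ht}(\alpha)\le R\}\le2R^2/N. \tag{4}$$

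### 2.3 A multihomogeneous component

Write $F=\sum F_{\mathbf m}$, where $F_{\mathbf m}$ has degree $m_b$ in block $b$ and $\sum m_b\omega_b=d$. Let $\nabla_b$ be the gradient in block $b$. Fix a component $G=F_{\mathbf m}$ and a block $b_0$ with
$$c:=\operatorname{codim}\{\nabla_{b_0}G=0\}\ge2.$$
They will be chosen in Sections 5 and 7.

Let $j=\sum m_b$, so that $2\le j\le D$. Let $*$ be a block with $m_*$ maximal, and write $x^*$ for its variables. Form a list $b(1),\dots,b(j)$ containing each block $b$ exactly $m_b$ times, with the copies of $*$ last. The symbol $h_i$ always denotes a vector supported in block $b(i)$, and $n_i$ is the size of that block.

Every other component has smaller degree than $G$ in some block. Therefore
$$\Gamma(h_1,\dots,h_j):=\partial_{h_1}\cdots\partial_{h_j}F=\partial_{h_1}\cdots\partial_{h_j}G.$$
This form is multilinear, and symmetric in arguments from the same block. By Euler's identity,
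$$(\nabla_{h_i}\Gamma)(x^{(b(1))},\dots,x^{(b(j))})=\frac{m_1!\cdots m_\nu!}{m_{b(i)}}\,\nabla_{b(i)}G(x). \tag{5}$$

For $j-m_*\le J\le j$, define
$$f_t(x,h)=\frac{\Delta_{t_1h_1}\cdots\Delta_{t_Jh_J}F(x)}{t_1\cdots t_J}\in\mathbb Z[t,x,h].$$
This polynomial is weighted homogeneous of degree $d$ in $(x,h)$, and each monomial involves every $h_i$. So its degree in $x^*$ is at most $j-J$. A monomial attaining that degree is multilinear in $h$ and contains no other $x$-variable. Hence the part of degree $j-J$ in $x^*$ is
$$g_J(x^*,h)=\Gamma(h_1,\dots,h_J,x^*,\dots,x^*)/(j-J)!,$$
which does not depend on $t$.

Call $J$ *admissible* if $J\ge2$ and $j-m_*<J\le j$. In that case $b(i)=b_0$ for some $i\le J$.

## 3. Complete sums and oscillatory integrals

We need local estimates that lose only a power of the degree in the exponent.

**Lemma 4.** *Fix a nonsingular form $g\in\mathbb Z[v_1,\dots,v_c]$ of degree $d'\ge2$, and let $f$ have leading form $g$.*

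1. *If $f$ has integer coefficients and $(a,q)=1$, then $\mathbb E_{v\bmod q}\,e(af(v)/q)\ll_g q^{-c/(4d')}$.*
2. *If $f$ has bounded real coefficients and $\psi$ is a bump, then $\int\psi\, e(\lambda f)\ll\max(1,|\lambda|)^{-c/(4d')}$.*

*Proof.* Let $\mathcal O$ be $\mathbb Z_p$ or a fixed bounded real interval, with the corresponding absolute value. For $0<\eta\le1$ put $\Omega=\{v\in\mathcal O^c:|\nabla f(v)|\le\eta\}$. We first prove, uniformly in $p$ and $f$, that
$$\operatorname{meas}\Omega\ll\eta^{c/d'}. \tag{6}$$
The argument is a form of the determinant method [BoP].

By the Nullstellensatz, the ideal $(\nabla g)\subset\mathbb Q[v]$ contains all forms of degree at least some $L_0$. Iterating, each monomial $v^\mu$ lies in $(\nabla g)^{k_\mu}$ for an integer $k_\mu\ge\max\{0,(|\mu|-L_0)/(d'-1)\}$. Here $|\mu|$ is the total degree of the multi-index $\mu$.

Take a homogeneous expression for $v^\mu$ in this power of the ideal, and replace $\nabla g$ by $\nabla f$. This gives a polynomial
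$$\phi_\mu=v^\mu+(\text{lower degree terms}),\qquad |\phi_\mu|\ll_\mu\eta^{k_\mu}\ \text{ on }\Omega.$$

Take distinct points $v_1,\dots,v_T\in\Omega$. Run through the monomials in order of increasing degree, and keep those whose vector of values at these points is independent of the earlier ones. We keep $T$ monomials, each of degree less than $T$. Let $\Sigma$ be the sum of their degrees, and let $\mathcal D=\det(v_i^\mu)\ne0$. By construction, adding lower degree terms to the kept monomials does not change $\mathcal D$.

The mean degree of $T$ distinct monomials tends to infinity with $T$. We can therefore fix $T=T(g)$ so large that always $\sum k_\mu\ge\Sigma/d'$. Then
$$|\mathcal D|=|\det(\phi_\mu(v_i))|\ll\eta^{\Sigma/d'}.$$

Now suppose that the points lie in a grid: $v_0+Q^{-1}\mathbb Z^c$ in the real case, or $v_0+\{1,\dots,Q\}^c$ in the $p$-adic case. We have $\mathcal D=\det((v_i-v_0)^\mu)$. In the real case this lies in $Q^{-\Sigma}\mathbb Z$. In the $p$-adic case it is an integer of ordinary size at most $T!\,Q^\Sigma$. Either way $|\mathcal D|\gg Q^{-\Sigma}$.

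The two bounds are incompatible if $Q$ is a small enough constant multiple of $\eta^{-1/d'}$. Each such grid therefore contains fewer than $T$ points of $\Omega$. Averaging over $v_0$ gives $\operatorname{meas}\Omega\le TQ^{-c}$. This proves (6), which is trivial when $\eta\gg1$.

For part 1, first let $q=p^l$. If $l=1$, use (De), or the trivial bound at the finitely many bad primes. If $l\ge2$, average over shifts by multiples of $p^{\lceil l/2\rceil}$. Only those $v$ with $p^{\lfloor l/2\rfloor}\mid\nabla f(v)$ survive, and (6) applies. In both cases we obtain $O(q^{-c/(3d')})$. Part 1 follows by the Chinese remainder theorem, since the product of the implied constants is $O(q^\varepsilon)$.

For part 2, assume $|\lambda|\ge1$ and put $\eta=|\lambda|^{-1/4}$. Use a smooth cutoff in $\nabla f/\eta$ to split the integral into parts with $|\nabla f|\le\eta$ and $|\nabla f|\ge\eta/2$. Bound the first by (6). In the second, each integration by parts along $\nabla f$ gains a factor $O(|\lambda|^{-1}\eta^{-2})=O(|\lambda|^{-1/2})$. ∎

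From now on put $\gamma=c/(4D^2)$.

**Lemma 5.** *Let $J$ be admissible, let $(a,q)=1$, and let $\Psi$ be a bump. Writing $\zeta=(x,h)$, we have*
$$\mathbb E_{\zeta\bmod q}\,e(af_t(\zeta)/q)\ll q^{-\gamma}\qquad(t\in\mathbb Z^J),$$
$$\int\Psi(\zeta)e(\lambda f_t(\zeta))\,d\zeta\ll\max(1,|\lambda|)^{-\gamma}\qquad(t\in[0,1]^J).$$

*Proof.* Let $L=\lfloor D\rfloor$. Substitute $x^*\mapsto x^*+y^L$, with coordinatewise powers, and $h\mapsto h+h'$. The monomials of $f_t$ outside $g_J$ acquire degree at most $L(j-J-1)+L$ in $(y,h')$. So the leading form in $(y,h')$ is $g_J(y^L,h')$, of degree $d'=L(j-J)+J\le D^2$.

Choose $i\le J$ with $b(i)=b_0$. By (5) and (G1), the variety $\nabla_{h_i}g_J=0$ has codimension at least $c$. The map $y\mapsto y^L$ is finite, so the singular locus of $g_J(y^L,h')$ also has codimension at least $c$. By Bertini's theorem, this form is nonsingular on some rational subspace of dimension $c$.

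We thus have a fixed integral polynomial map $\Pi$ and a fixed nonsingular form $g$ in $c$ variables such that $v\mapsto f_t(\zeta+\Pi(v))$ has leading form $g$ for all $t$ and $\zeta$. Replace $\zeta$ by $\zeta+\Pi(v)$ in the sum or integral. Average over $v$, modulo $q$ or against a fixed bump, and apply Lemma 4 for each $\zeta$. ∎

## 4. Dilated differencing

**Lemma 6.** *Fix $A,A'\ge1$. For any $\phi:\mathbb Z^n\to\mathbb R$, put $S_\phi=V^{-1}\sum_{|\bar x|\le A}e(\phi(x))$.*

1. *If $u$ is a random integer vector with $|\bar u|\le A'$, then for some $\theta\in\mathbb R^n$*
$$S_\phi\ll N^\varepsilon\,\mathbb E_{|\bar x|\le A+A'}\big|\mathbb E_u\,e(\phi(x+u)+\theta\cdot u)\big|.$$
2. *Let $2\le J\le j$, $q_i\in\mathbb N$, $L_i\ge1$ and $q_iL_i\le P_{b(i)}$. There are bumps $W_0,\dots,W_J$, with $W_1,\dots,W_J$ supported in $|\cdot|<1$, such that*
$$|S_\phi|^{2^J}\ll N^\varepsilon\Big|\sum_{x,h}\frac{W_0(\bar x)}V\prod_{i=1}^J\frac{W_i(h_i/L_i)}{L_i^{n_i}}\;e\big(\Delta_{q_1h_1}\cdots\Delta_{q_Jh_J}\phi(x)\big)\Big|.$$

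*Proof.* For part 1, replace $x$ by $x+u$ and average over $u$. Then expand the indicator function of the original box as a Fourier integral. Its Fourier transform has $L^1$ norm $O((\log N)^n)$.

For part 2, take $u=\sum q_ik_i$ with independent integer vectors $k_i$ in block $b(i)$. Give $k_i$ probability proportional to $\psi(k_i/L_i)$, where $\psi\ge0$ is a bump supported in $|\cdot|<1/2$ with $\psi(0)>0$. Let primes denote independent copies. Then $J$ applications of Cauchy–Schwarz give
$$\big|\mathbb E_ue(\phi(x+u)+\theta\cdot u)\big|^{2^J}\le\mathbb E_{k,k'}\,e\big(\Delta_{q_1(k_1-k_1')}\cdots\Delta_{q_J(k_J-k_J')}\phi(x+u')\big).$$
The linear phase has disappeared because $J\ge2$.

The right side is nonnegative. After Hölder's inequality we may therefore majorise the range of $x$ by a bump. Finally, fix the $k'$ giving the largest contribution, put $h_i=k_i-k_i'$, and translate $x$ by $u'$. ∎

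Put $\delta_0=1/(2D^2)$ and $Y=X^{1/(2D)}$.

**Proposition 7.** *Let $J$ be admissible and let $\alpha=a/(q_0q_1\cdots q_J)+\beta$ with $(a,q_0)=1$. Given $t_1,\dots,t_J\in(0,1]$, put*
$$\lambda=N\beta t_1\cdots t_J,\qquad R_0=q_0\max(1,|\lambda|).$$
*Suppose that $R_0X^{\delta_0}\le X$, and that $R_0X^{\delta_0}q_i/t_i\le P_{b(i)}$ for $1\le i\le J$. Then*
$$S(\alpha)\ll N^\varepsilon R_0^{-\gamma/2^J}.$$

*Proof.* Apply Lemma 6(2) with $L_i=t_iP_{b(i)}/q_i$. The differenced phase is
$$\frac a{q_0}f_{(q_1,\dots,q_J)}(x,h)+\lambda f_t(\bar x,h_1/L_1,\dots,h_J/L_J).$$
Split $(x,h)$ into classes modulo $q_0$ and apply Poisson summation. Each variable has scale at least $X^{\delta_0}q_0\max(1,|\lambda|)$. Integration by parts therefore shows that the nonzero frequencies are negligible in total. The zero frequency is a complete average modulo $q_0$ times an oscillatory integral. By Lemma 5 it is $O(R_0^{-\gamma})$. ∎

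**Corollary 8.** *For every $\alpha$, we have $S(\alpha)\ll N^\varepsilon\min(\operatorname{ht}(\alpha),Y)^{-\gamma/2^j}$.*

*Proof.* Take $J=j$. Write $\alpha=a/r+\beta$ with $(a,r)=1$, $r\le X^{1/2}$ and $r|\beta|\le X^{-1/2}$.

If $N|\beta|\le Y$, take $q_0=r$ and $q_i=t_i=1$ for $i\ge1$. Then $\operatorname{ht}(\alpha)\le R_0\le X^{3/4}$, and Proposition 7 applies.

Otherwise take $q_1=r$ and all other $q_i=1$, including $q_0$. The intervals $[YX^{\delta_0}q_i/P_{b(i)},1]$ are nonempty. The product of their left endpoints is
$$(YX^{\delta_0})^jr/N\le YX^{1/2}r/N\le Y/(N|\beta|)<1.$$
So we can choose $t_i$ in these intervals with product $Y/(N|\beta|)$. Proposition 7 applies with $R_0=Y$. ∎

## 5. Proof of Theorem 1

There are at most $(D+1)^{\nu-1}$ components. The intersection of all the cones $\{\nabla_bF_{\mathbf m}=0\}$ lies in the singular locus of $F$. By (G1), we can choose $G$ and $b_0$ with
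$$c\ge\frac{n-\sigma}{\nu(D+1)^{\nu-1}}.$$
Put
$$\rho=\Big\lfloor\frac D{500\nu}\Big\rfloor,\qquad J_0=\lceil D-\rho/2\rceil+5,\qquad Z=X^{9/20}.$$
Since $J_0<(1-\frac1{1000\nu})D+7$, the hypothesis gives
$$c\ge16D^4\,2^{J_0}. \tag{7}$$

Write $R=\operatorname{ht}(\alpha)$. We shall prove that, for every $\alpha$,
$$S(\alpha)\ll N^\varepsilon R^{-81/40}. \tag{8}$$
By (4) and dyadic summation, this gives $\int_{\mathfrak m}|S|\ll N^{-1+\varepsilon}X^{-1/240}$. Theorem 1 then follows from Lemma 3.

For $J\le J_0$, (7) gives $\gamma/2^J\ge4D^2$. Also $Y\ge R^{1/D^2}$, because $R\le N^{1/2}$. So (8) holds whenever Proposition 7 applies with $J\le J_0$ and $R_0\gg\min(R,Y)$. In particular, Corollary 8 settles the case $j\le J_0$.

Assume from now on that $j>J_0$. Since $j\le D$ and $m_*\ge j/\nu>0.999D/\nu$, we have
$$\rho\ge12,\qquad m_*>499\rho,\qquad J_0>499\rho. \tag{9}$$
Also $j-J_0<\rho/2$, so $J_0$ is admissible. There are three cases.

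### Case A: $R>X^\rho$

Put $J=J_0$, $Q=X^{1-1/D}$, $U=N/Q^J$ and $\eta=Y/U$. Then $X\le U\le X^{\rho/2-4}$. We claim that there are integers $q_1,\dots,q_J\in(Q/2,Q]$ and $a$ with
$$\eta\le q_1\cdots q_J\,\alpha-a\le2\eta. \tag{10}$$
Given this, Proposition 7 applies with $q_0=1$, $t_i=1$ and $R_0\asymp Y$, and (8) follows.

Suppose that (10) has no solution. Take a bump $\psi$ supported in $[1,2]$ with integral 1. Average the identity
$$\sum_a\psi\big((\theta-a)/\eta\big)=\eta\sum_h\hat\psi(\eta h)e(h\theta)$$
over $\theta=q_1\cdots q_J\alpha$. The left side vanishes, and the terms with $|h|>U$ are negligible. Hence
$$1\ll\sum_{1\le h\le U}\big|\mathbb E_{q_1,\dots,q_J}\,e(hq_1\cdots q_J\alpha)\big|. \tag{11}$$

By Dirichlet's theorem, there is a reduced fraction $a'/r$ with $r\le N/X^\rho$ and $|r\alpha-a'|\le X^\rho/N$. Since $R>X^\rho$, we have $r>X^\rho$.

Group the variables in (11) as $v_1=hq_1\cdots q_{\lfloor J/2\rfloor}$ and $v_2=q_{\lfloor J/2\rfloor+1}\cdots q_J$. They have ranges $M_1,M_2\ge X^\rho$ with $M_1M_2=N$. The resulting bilinear sum has coefficients $O(N^\varepsilon)$ by the divisor bound. Apply Cauchy–Schwarz and the standard estimate
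$$\sum_{|v|\le M_2}\min(M_1,\|\alpha v\|^{-1})\ll(M_2/r+1)(M_1+r\log2r).$$
The right side of (11) is then
$$\ll N^\varepsilon U\Big(\frac1r+\frac1{M_1}+\frac1{M_2}+\frac rN\Big)^{1/2}\ll N^\varepsilon UX^{-\rho/2}\le N^\varepsilon X^{-4}.$$
This contradiction proves the claim.

### Case B: $R\le X^\rho$, with no large prime in the denominator

Write $\alpha=a/r+\beta$ with $(a,r)=1$ and $R=r\Lambda$, where $\Lambda=\max(1,N|\beta|)$.

**Lemma 9.** *Suppose that $r_1$ has no prime factor exceeding $Z$, and that $r_1\Lambda\le X^\rho$. There are $5\rho$ pairs $(q_i,t_i)\in\mathbb N\times(0,1]$ with*
$$\prod q_i=r_1,\qquad\prod t_i=\Lambda^{-1},\qquad\min(r_1\Lambda,Z^{1/2})\le\max_i\,(q_i/t_i)\le Z.$$

*Proof.* Call $q/t$ the size of the pair $(q,t)$. Start with a pair $(p,1)$ for each prime factor of $r_1$, counted with multiplicity, and with $K$ pairs $(1,\Lambda^{-1/K})$, where $K$ is large. Repeatedly multiply together two pairs whose sizes have product at most $Z$.

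If one pair remains, it has size $r_1\Lambda$. If $I\ge2$ pairs remain, any two sizes have product exceeding $Z$. The largest size then exceeds $Z^{1/2}$, and $Z^I<(r_1\Lambda)^2\le X^{2\rho}$, so $I\le5\rho$. Pad with pairs $(1,1)$. ∎

Suppose that $r$ has no prime factor exceeding $Z$. Apply Lemma 9 with $r_1=r$. Label the largest pair $(q_0,t_0)$, and pad the others to $J_0$ pairs. Then $R_0=q_0/t_0\ge\min(R,Y)$ and $R_0q_i/t_i\le X^{9/10}$. So Proposition 7 gives (8).

### Case C: $R\le X^\rho$, with a large prime in the denominator

**Proposition 10.** *With the notation of Case B, suppose that $r$ has a prime factor exceeding $Z$. Then $S(\alpha)\ll N^\varepsilon Z^{-9\rho/2}$.*

Since $Z^{9\rho/2}=X^{81\rho/40}\ge R^{81/40}$, this gives (8) and completes the proof of Theorem 1.

## 6. Proof of Proposition 10

Write $r=r_1r_2$, where $r_2>1$ collects all the prime factors exceeding $Z$. Put
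$$k=33\rho,\qquad\ell=116\rho,\qquad M=\binom{k+\ell}k,\qquad s=\ell M.$$
We need two numerical inequalities:
$$s<\binom{264\rho}{24\rho},\qquad(9\rho+1)\,s\,2^{j-\ell}\le c. \tag{12}$$
Recall that $\binom{u+v}u$ lies between $\mathcal H/(u+v+1)$ and $\mathcal H$, where $\mathcal H=(u+v)^{u+v}/(u^uv^v)$. We have
$$\log_2\frac{149^{149}}{33^{33}116^{116}}=113.66\ldots,\qquad\log_2\frac{264^{264}}{24^{24}240^{240}}=116.02\ldots$$
Thus $s\le116\rho\,2^{114\rho}$ and $\binom{264\rho}{24\rho}\ge2^{116\rho}/(264\rho+1)$. The first inequality in (12) follows because $116\rho(264\rho+1)<4^\rho$ for $\rho\ge12$. The left side of the second is at most $1160\rho^2\,2^{j-2\rho}\le D^22^{J_0}$, so it follows from (7).

### Step 1. Pigeonholing power sums

Let $y_1,\dots,y_k$ be independent uniform integer vectors in block $*$ with $|y_i|<Z$. Let $z$ be uniform in $[1,Z]^k\cap\mathbb Z^k$, and write $z\cdot y=\sum z_iy_i$. Lemma 6(1) with $u=z\cdot y$, followed by Hölder's inequality, gives
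$$|S(\alpha)|^{2s}\ll N^\varepsilon\,\mathbb E_y\mathbb E_x|T(x,y)|^{2s},$$
where $x$ runs over a box $|\bar x|\le A$ and
$$T(x,y)=\mathbb E_z\,e\big(\alpha F(x+z\cdot y)+\theta\cdot(z\cdot y)\big).$$

Expand $F(x+z\cdot y)=\sum_\mu z^\mu F_\mu(x;y)$. Here $F_\mu=\partial_{y_1}^{\mu_1}\cdots\partial_{y_k}^{\mu_k}F/\mu!$ has integer coefficients. For $\mathbf z=(z^{(1)},\dots,z^{(2s)})$, put
$$\xi_\mu=\sum_{i=1}^{2s}\pm(z^{(i)})^\mu,\qquad\Phi(x;y)=\sum_{i=1}^{2s}\pm F(x+z^{(i)}\cdot y)=\sum_\mu\xi_\mu F_\mu(x;y),$$
with sign $+$ for $i\le s$ and $-$ otherwise.

Write $T^s$ as an average over $s$-tuples. Sort the tuples by their $M$ power sums of degree at most $\ell$. There are at most $(sZ^\ell)^M\ll Z^s$ classes. Cauchy–Schwarz over the classes gives
$$|S(\alpha)|^{2s}\ll N^\varepsilon Z^s\,\mathbb E_{\mathbf z}\Big[\mathbf 1(\xi_\mu=0\text{ for }|\mu|\le\ell)\;\mathbb E_y\big|\mathbb E_x\,e(\alpha\Phi(x;y))\big|\Big]. \tag{13}$$
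The term involving $\theta$ has cancelled, because the linear power sums agree.

Call $\mathbf z$ *degenerate* if $r_2\mid\xi_\mu$ for all $|\mu|\le480\rho$. We prove two statements:

* **(a)** The proportion of degenerate $\mathbf z$ is $O(Z^{-(9\rho+1)s})$.
* **(b)** For every other $\mathbf z$ counted in (13), $\ \mathbb E_y|\mathbb E_xe(\alpha\Phi)|\ll N^\varepsilon Z^{-c/2^{j-\ell}}$.

With (12) and (13), these give $|S(\alpha)|^{2s}\ll N^\varepsilon Z^{-9\rho s}$, which is the proposition.

### Step 2. Proof of (a)

Fix a prime $p\mid r_2$, so that $p>Z$, and work over $\overline{\mathbb F}_p$. Let $\mathcal P$ be the space of polynomials in $k$ variables of degree at most $240\rho$. If $\mathbf z$ is degenerate, then
$$\sum_{i=1}^{2s}\pm f(z^{(i)})g(z^{(i)})=0\qquad(f,g\in\mathcal P).$$
So the space of vectors $(f(z^{(i)}))_{i\le2s}$, for $f\in\mathcal P$, is self-orthogonal for a nondegenerate bilinear form in $2s$ variables. Its dimension is therefore at most $s$. Hence there is a set $I$ of $s$ indices such that any $f\in\mathcal P$ vanishing at the points indexed by $I$ vanishes at all $2s$ points.

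There are $O(1)$ choices of $I$. Fix $I$ and the points it indexes. Let $\mathcal W$ be the common zero set of all $f\in\mathcal P$ vanishing at those points; this is their finite-degree Zariski closure in the sense of [NW]. The restriction of $\mathcal P$ to $\mathcal W$ has dimension at most $s$.

If $\dim\mathcal W\ge24\rho$, then some $24\rho$ coordinates are algebraically independent on a component of $\mathcal W$. The restriction then has dimension at least $\binom{264\rho}{24\rho}$, contrary to (12). Thus $\dim\mathcal W\le24\rho-1$.

The integers in $[1,Z]$ are distinct modulo $p$. By (G2), each of the other $s$ points lies in $\mathcal W$ with probability $O(Z^{-9\rho-1})$, independently. This proves (a).

### Step 3. Reduction of (b) to a congruence

Let $l$ be the least $|\mu|$ with $r_2\nmid\xi_\mu$. Then $\ell<l\le480\rho$. Put $J=j-l$. By (9), the last $19\rho$ of the blocks $b(1),\dots,b(J)$ equal $*$.

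Take $(q_i,t_i)$ for $i\le5\rho$ from Lemma 9, applied to $r_1$ and $\Lambda$. Put $q_i=t_i=1$ for $5\rho<i\le J$. Set
$$L_J=X,\qquad L_i=Z^2\quad(J-3\rho\le i<J),\qquad L_i=Z\quad(i<J-3\rho).$$
Then $t_i':=q_iL_i/P_{b(i)}\le t_i$ for all $i$. For fixed $y$, apply Lemma 6(2) to $\alpha\Phi(\cdot\,;y)$, and write $\boldsymbol\Delta=\Delta_{q_1h_1}\cdots\Delta_{q_Jh_J}$.

Each $\boldsymbol\Delta F_\mu/r_1$ is an integer. The weighted degree of $F_\mu$ in $x$ is $d-|\mu|\omega_*$, while the weights of $h_1,\dots,h_J$ sum to $d-l\omega_*$. Hence $\boldsymbol\Delta F_\mu=0$ for $|\mu|>l$, and $\boldsymbol\Delta F_\mu=r_1\partial_{h_1}\cdots\partial_{h_J}F_\mu$ for $|\mu|=l$. Since $r_2\mid\xi_\mu$ for $|\mu|<l$, it follows that
$$\frac ar\boldsymbol\Delta\Phi\equiv\frac a{r_2}\Theta\pmod1,\qquad\Theta(y,h)=\sum_{|\mu|=l}\frac{\xi_\mu}{\mu!}\,\Gamma(h_1,\dots,h_J,y^{[\mu]}).$$
Here $y^{[\mu]}$ lists each $y_i$ exactly $\mu_i$ times.

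The rest of the phase is
$$\beta\boldsymbol\Delta\Phi=N\beta\,t_1'\cdots t_J'\sum_{i=1}^{2s}\pm f_{t'}\big(\overline{x+z^{(i)}\cdot y},\,h_1/L_1,\dots,h_J/L_J\big).$$
Since $N|\beta|\prod t_i'\le1$, this is a polynomial in $h_J/X$ with bounded coefficients. Its exponential can be absorbed into the bump $W_J$.

The form $\Theta$ is linear in $h_J$, and $X/Z^2=X^{1/10}$. By Poisson summation, the sum over $h_J$ is negligible unless $\|(a/r_2)\nabla_{h_J}\Theta\|<Z^{-2}$. Thus, up to a negligible error,
$$|\mathbb E_xe(\alpha\Phi)|^{2^J}\ll N^\varepsilon\Pr_{|h_i|<L_i\ (i<J)}\Big(\Big\|\frac a{r_2}\nabla_{h_J}\Theta\Big\|<Z^{-2}\Big).$$

For each of the $3\rho$ indices with $L_i=Z^2$, the form $\Theta$ is symmetric and bilinear in $h_i,h_J$. Apply (Sh) to these $h_i$ in turn, with $U=Z^2$ and $K=Z$. Each application costs only a constant factor in the probability. It shrinks the range of $h_i$ to $Z$ and divides the threshold by $Z$.

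The final threshold is $Z^{-2-3\rho}<X^{-\rho}\le1/r_2$. Since $(a,r_2)=1$, we obtain, again up to a negligible error,
$$\mathbb E_y|\mathbb E_xe(\alpha\Phi)|^{2^J}\ll N^\varepsilon\Pr_{|y|,|h|<Z}\big(\nabla_{h_J}\Theta\equiv0\bmod r_2\big). \tag{14}$$

### Step 4. Counting solutions of the congruence

Let $r_3$ be the greatest common divisor of $r_2$ and all $\xi_\mu$ with $|\mu|=l$. Then $r_3\ne r_2$, so we can choose a prime $p\mid r_2/r_3$. Put $\xi'_\mu=\xi_\mu/r_3$ and $\Theta'=\Theta/r_3$. Some $\xi_\mu'$ is nonzero modulo $p$, and the congruence in (14) implies $\nabla_{h_J}\Theta'\equiv0\pmod p$. Note that $p>Z$ is large.

Over $\overline{\mathbb F}_p$, the codimension of $\mathcal V_i=\{(y,h):\nabla_{h_i}\Theta'=0\}$ does not depend on $i$. This is the symmetry of geometric rank [KMZ]. To see it, write $\Theta'=h_i^TAh_{i'}$, where the matrix $A$ depends on the remaining variables. Both $\mathcal V_i$ and $\mathcal V_{i'}$ have codimension
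$$\min_t\big(t+\operatorname{codim}\{\operatorname{rank}A=t\}\big).$$

Choose $i\le J$ with $b(i)=b_0$. Choose $\kappa\in\overline{\mathbb F}_p^{\,k}$ with $\sum_{|\mu|=l}\xi_\mu'\kappa^\mu/\mu!\ne0$. By (5), the linear substitution
$$y=(\kappa_1x^*,\dots,\kappa_kx^*),\qquad h=(x^{(b(1))},\dots,x^{(b(J))})$$
turns $\nabla_{h_i}\Theta'$ into a nonzero multiple of $\nabla_{b_0}G(x)$. So (G1) gives $\operatorname{codim}\mathcal V_J=\operatorname{codim}\mathcal V_i\ge c$.

Each residue class modulo $p$ meets $(-Z,Z)$ at most twice. By (G2), the probability in (14) is $O(Z^{-c})$. Hölder's inequality and $J<j-\ell$ now give (b). This proves Proposition 10, and with it Theorem 1. ∎

## 7. Proof of Theorem 2

Here we carry the argument of [DW2, §§2–3] over to one bihomogeneous component. We quote three results, none of which was used for Theorem 1.

* **[FY, Lemma 2.6]** If a bihomogeneous form $G$ of degree at least 2 has positive degree in block $b$, then $\operatorname{codim}\{\nabla G=0\}\le2\operatorname{codim}\{\nabla_bG=0\}$.
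* **[FY, Theorem 1.3, bidegree $(1,1)$]** If $F$ has a component $G$ of bidegree $(1,1)$ with $\operatorname{codim}\{\nabla G=0\}>2D$, then (1) and the positivity criterion hold.
* **[DW2, Lemma 2.3]** Let $f\in\mathbb Z[v_1,\dots,v_m]$ have bounded degree at least 2. Suppose that its leading form has singular locus of codimension $c'$ modulo a prime $p\ge B$. Then, for a bump $W$ and $p\nmid a$,
$$B^{-m}\sum_vW(v/B)e(af(v)/p)\ll(\sqrt p/B)^{c'}. \tag{15}$$

We may restrict (15) to a box at the cost of a factor $B^\varepsilon$. Indeed, expand the indicator of the box as in Lemma 6(1), and write each frequency as $v'/p+\theta'$ with $|\theta'|\le1/p$. The first part is absorbed into $f$ and the second into $W$.

**Choice of component.** For a bidegree $\mathbf m$ of total degree $j$, put
$$J_1=\min(m_1,m_2),\qquad\tau_{\mathbf m}=\max\{2^{j+1}-4,\ D2^{J_1+1}\}.$$
Distinct bidegrees have distinct $j\in[2,D]$. Since $J_1\le\lfloor j/2\rfloor$, we get
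$$2\sum\tau_{\mathbf m}\le8\cdot2^D+16D\,2^{D/2}.$$
Also $\tau_{\mathbf m}\le D2^{j-1}$, except that $\tau_{(1,1)}=4D$. Hence $2\sum\tau_{\mathbf m}\le2D\cdot2^D$ as well.

By (G1), some $G=F_{\mathbf m}$ has $\operatorname{codim}\{\nabla G=0\}>2\tau_{\mathbf m}$. If $\mathbf m=(1,1)$, we are done by the second quoted result. Otherwise $m_*\ge2$, and the first quoted result lets us take $b_0=*$ with $c>\tau_{\mathbf m}$.

**A pointwise bound.** Let $1\le T\le T_1:=X^{1/2^{J_1+1}}$. Put $H_i=T^{2^i}$ and $B=P_*$. Let $J\in[J_1,j-2]$ be the largest integer with $H_J\le B^{1/2}$. Let $\mathcal Q$ be the set of products $pq_1\cdots q_J$ with $p$ prime and
$$(B/H_J)^2<p\le2(B/H_J)^2,\qquad1\le q_i\le P_{b(i)}/H_i.$$
We claim that
$$S(\alpha)\ll N^\varepsilon T^{-c}\quad\text{if }\ \|\alpha-a/q\|\le1/N,\ \ q\in\mathcal Q,\ \ (a,q)=1. \tag{16}$$

Let $S_0=S(\alpha)$. Let $S_i$ be the sum, normalised by $V^{-1}$, obtained by differencing with shifts $q_1h_1,\dots,q_ih_i$. Van der Corput's inequality gives
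$$|S_{i-1}|^2\ll\mathbb E_{|h_i|<H_i}|S_i|.$$
For fixed $h_1,\dots,h_i$, let $c_i$ be the codimension over $\overline{\mathbb F}_p$ of
$$\{(h_{i+1},\dots,h_J,x^*):\nabla_{x^*}g_J=0\}.$$
By (5) and (G1), $c_0\ge c$.

The sum $S_J$ runs over a box. Its phase is $af_{(q_1,\dots,q_J)}/p$ plus a polynomial in $\bar x$ with bounded coefficients. Applying (15) in $x^*$ gives $S_J\ll N^\varepsilon H_J^{-c_J}$; this is trivial if $c_J=0$.

By elimination theory and the fibre dimension theorem, the $h_i$ with $c_i\le t$ lie on a variety of bounded degree and codimension at least $c_{i-1}-t$. So (G2) gives $\mathbb E_{h_i}H_i^{-c_i}\ll H_i^{-c_{i-1}}$. Since $H_i=H_{i-1}^2$, downward induction gives $S_i\ll N^\varepsilon H_i^{-c_i}$. This proves (16).

**The exceptional set.** Put
$$Q=(B/H_J)^2\prod_{i=1}^{J}P_{b(i)}/H_i.$$
Increasing $J$ by one multiplies this expression by $B/H_{J+1}^2$. By the maximality of $J$, each such step up to $j-2$ decreases it. Hence $Q\ge NT^{2-2^j}$. Also $\mathcal Q\subset[1,2Q]$, and $|\mathcal Q|\gg QN^{-\varepsilon}$ by the divisor bound.

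Following Jutila [J] and [DW2], consider the number of fractions as in (16) within $1/N$ of $\alpha$. This function of $\alpha$ has mean $\gg Q^2N^{-1-\varepsilon}$. The Ramanujan sum modulo $q$ at $h$ is at most $\gcd(q,h)$ in absolute value. So for $h\ne0$ the $h$th Fourier coefficient is
$$\ll Q|h|^\varepsilon\min(1/N,1/|h|).$$
By Parseval's identity, the variance is $O(Q^2N^{-1+\varepsilon})$. Chebyshev's inequality now shows that the bound in (16) holds outside a set of measure
$$\ll N^{1+\varepsilon}Q^{-2}\le N^{-1+\varepsilon}T^{2^{j+1}-4}.$$

**Conclusion.** By Corollary 8, $|S|\le N^{-\delta_1}$ on $\mathfrak m$ for some $\delta_1>0$. Splitting $\mathfrak m$ dyadically by the size of $|S|$ gives
$$\int_{\mathfrak m}|S|\ll N^\varepsilon T_1^{-c}+N^{-1+\varepsilon}\sup_{T\ge N^{\delta_1/c}}T^{2^{j+1}-4-c}.$$
Since $c>\tau_{\mathbf m}$, both terms are $O(N^{-1-\delta})$ for some $\delta>0$. Lemma 3 completes the proof. ∎
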